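# Voiculescu's free entropy dimensions δ₀, δ and δ* are all different

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a pair of self-adjoint variables in a Connes-embeddable tracial von Neumann algebra for which $1=\delta_0<\delta<\delta^*=2$. The pair has finite non-microstates free entropy $\chi^*$, yet generates a strongly 1-bounded algebra. It also disproves the linear change of variables formula, the chain rule and the mutual information formula for $\chi^*$. The proof uses the Nica–Shlyakhtenko–Speicher factorization of operator-valued cumulants, applied to covariances that are not positive.

## 1. Introduction

For a self-adjoint $m$-tuple $Z$ in a tracial von Neumann algebra, put $Z_t=Z+\sqrt t\,S$, where $S$ is a standard semicircular family free from $Z$. Let $\chi$ and $\chi^*$ be the microstates and non-microstates free entropies [V2, V5]. Voiculescu's free entropy dimension is
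$$\delta(Z)=m+\limsup_{t\to0}\frac{\chi(Z_t)}{|\log\sqrt t|}.$$
Using the entropy of $Z_t$ in the presence of $S$ gives $\delta_0$ [V3], the version used in applications to von Neumann algebras. Using $\chi^*(Z_t)$ gives the non-microstates dimension $\delta^*$ (see [CS]).

### Previous results

Biane, Capitaine and Guionnet proved $\chi\le\chi^*$ [BCG], so
$$\delta_0\le\delta\le\delta^*.$$
The three agree for one variable and for tuples with $\chi>-\infty$. By Dabrowski [D], they also agree for Connes-embeddable tuples with Lipschitz conjugate variables. Non-embeddable tuples exist by [MIP], and have $\delta_0=-\infty$ simply because they have no microstates.

OpenAI recently constructed a tuple with $-\infty<\chi<\chi^*$ [O1], and Jekel gave a variant [Je]. Their explicit examples have $2^{64}+1$ and about $5.5\cdot10^{15}$ variables respectively. Since $\chi$ is finite there, the three dimensions agree on them. The isomorphism of the free group factors [O2] shows that each dimension depends on the choice of generators, but does not compare the dimensions on one tuple.

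To my knowledge, neither inequality above was known to be strict for any embeddable tuple. The question whether $\delta=\delta_0$ is recorded in [Vs, §2.4]. The comparison with $\delta^*$ is the dimension form of Voiculescu's unification problem.

### New results

**Theorem A.** For every $n\ge1$, some Connes-embeddable tracial von Neumann algebra contains a standard free semicircular family $X=(X_1,\dots,X_n)$ and a variable $Y$, uniformly distributed on $[-1,1]$, such that
$$\delta_0(X,Y)=1,\qquad 1+\tfrac34n\le\delta(X,Y)\le n+1-\tfrac{n}{18000},\qquad\delta^*(X,Y)=n+1.$$
Moreover $\chi^*(X,Y)>-\infty$, whereas $\chi(X,Y)=-\infty$ and $W^*(X,Y)$ is strongly 1-bounded.

For $(n+1)$-tuples generating a diffuse embeddable algebra, this gap between $\delta_0$ and $\delta^*$ is the largest possible.

**Theorem B.** For the same tuple, $\chi^*(X)$, $\chi^*(Y)$ and $\chi^*(X,Y)$ are finite, but:

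1. $\chi^*(X,KY)-\log K\to-\infty$ as $K\to\infty$. So the change of variables formula for $\chi^*$ fails even for linear maps.
2. $\chi^*(X:W^*(Y))=-\infty$. So the chain rule $\chi^*(X,Y)=\chi^*(X:W^*(Y))+\chi^*(Y)$ fails.
3. The mutual free information $i^*(W^*(X);W^*(Y))$ of [V6] is infinite. So it differs from $\chi^*(X)+\chi^*(Y)-\chi^*(X,Y)$. For $n=1$, this answers a question recorded in [U, Introduction].

**Theorem C.** For every $m\ge2$ and $R>0$, there is a self-adjoint $m$-tuple with $-\infty<\chi<\chi^*-R$.

### Method and credits

Nica, Shlyakhtenko and Speicher [NSS] study one variable over two different algebras of scalars, and detect freeness by factorization of its cumulants. Our $X$ is semicircular over $W^*(Y)$, with a singular covariance $\eta$. Singularity forces $\delta_0=1$, by a mechanism due to Voiculescu [V3] and developed by Hayes [H].

We nevertheless write $\eta=(\eta-\varepsilon^2\tau)+\varepsilon^2\tau$. Factorization then splits a free semicircular summand off $X$. The remainder is only a formal variable, since $\eta-\varepsilon^2\tau$ is not positive. The main step shows that its joint law with the *noisy* variable $Y_t$ is positive, and even embeddable.

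This step needs a multivariable form of a theorem of Bercovici and Voiculescu [BV], proved in Section 3. The proof uses free transport in the spirit of [GS, DGS]. It also uses an expansion in higher conjugate variables that appears in [O1, Je]. Finally, $\chi^*$ is controlled by Voiculescu's liberation identity, the other main tool of [NSS].

## 2. Preliminaries and the example

Constants $c,C>0$ depend only on $n$ and may change from line to line.

The conjugate variable $\xi$ of a self-adjoint $Z$ relative to a $*$-algebra $B$ lies in $L^2(B,Z)$ and satisfies $\tau(\xi P)=(\tau\otimes\tau)(\partial_ZP)$ for $P\in B\langle Z\rangle$. For a tuple, each conjugate variable is taken relative to $B$ and the other entries. Then $\Phi^*(Z:B)=\sum_i\|\xi_i\|_2^2$, and
$$\chi^*(Z:B)=\frac m2\log 2\pi e+\frac12\int_0^\infty\Big(\frac m{1+s}-\Phi^*(Z_s:B)\Big)\,ds.$$
We omit $B$ when $B=\mathbb C$. We use the following known facts.

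**(F1)** [V2, V5, BCG] The entropy $\chi$ is upper semicontinuous for bounded convergence in law. For a single variable $W$, $\chi(Z,KW)=\chi(Z,W)+\log K$. Also $\chi\le\chi^*<\infty$, with equality for one variable, and $\chi^*(Z_t)$ is nondecreasing in $t$.

**(F2)** [V5] If a standard semicircular $S$ is free from $B\langle Z\rangle$, the conjugate variable of $Z+\varepsilon S$ relative to $B$ is $\varepsilon^{-1}E_{W^*(B,Z+\varepsilon S)}(S)$. Enlarging $B$ can only increase the $L^2$-norm of a conjugate variable.

**(F3)** ([V6]; [NSS, Corollary 5.11] with $D=\mathbb C$) If $\Phi^*(Z)<\infty$, then $\sum_i[\xi_i,Z_i]=0$.

**(F4)** [Ju, Corollaries 1.4 and 3.5] Fix a cutoff larger than all $\|Z_i\|$. Take the $\varepsilon$-covering number in $\|\cdot\|_2$ of a space of $N\times N$ microstates of $Z$ with this cutoff, and apply $\limsup_NN^{-2}\log$. Let $\mathbb K_\varepsilon(Z)$ be the infimum of this over all moment tolerances. Suppose that $\mathbb K_\varepsilon(Z)\le|\log\varepsilon|+O(1)$ as $\varepsilon\to0$, and that some entry of $Z$ has finite entropy. Then $W^*(Z)$ is strongly 1-bounded. If it is also embeddable, every finite generating tuple has $\delta_0=1$.

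### The example

Let $\Omega=\{\pm1\}^{\mathbb N}$, a compact group, and let $A=L^\infty(\Omega)$ with Haar integral $\tau$. Write $r_j$ for the coordinates and $r_F=\prod_{j\in F}r_j$ for the characters. The variable
$$Y=\sum_{j\ge1}2^{-j}r_j$$
is uniform on $[-1,1]$ and generates $A$.

Put $J_0=0$. For $k\ge1$, put $J_k=10^k$, $\Omega_k=\{\pm1\}^{J_k}$ and $d_k=2^{J_k}$, so that $d_{k+1}=d_k^{10}$. Let $D_k\subset A$ consist of the functions of the first $J_k$ coordinates. Its minimal projections are denoted $p_a$, $a\in\Omega_k$.

The $k$th *block* is the set of indices $J_{k-1}<j\le J_k$. Let $2q$ be its size. Define $f_k$ as $r_{J_k}$ times $q-1$ factors $\frac12(1+r_i+r_j-r_ir_j)$, taken over disjoint pairs of other indices in the block. Then $f_k$ is $\pm1$-valued and has mean zero. Its Fourier coefficients have modulus at most $2^{1-q}$.

Fix $\ell\in\mathbb N\cup\{\infty\}$. Put $\gamma_k=d_k^{-1/50}$ for $k\le\ell$, and $\gamma_k=1$ for $k>\ell$. Theorems A and B use $\ell=\infty$. Our constants never depend on $\ell$.

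Let $\nu$ be the probability measure on $\Omega$ whose marginal on $\Omega_k$ has density
$$\sigma_k=\prod_{j\le k}\big(1+(1-\gamma_j)f_j\big).$$
Let $\eta(f)=\nu*f$, so that $\eta(r_F)=\hat\nu(F)r_F$. With $g_k=\prod_{j\le k}\gamma_j$, we have
$$p_a\,\eta(p_b)=\frac{\sigma_k(ab)}{d_k}\,p_a,\qquad \sigma_k\ge g_k\ge d_k^{-1/45},\tag{2.1}$$
$$|\hat\nu(F)|\le2d_k^{-9/2}\quad\text{if }F\not\subset\{1,\dots,J_k\}.\tag{2.2}$$

Let $X_1,\dots,X_n$ be $A$-valued semicircular variables with covariance $\eta$, free over $A$. Since $\eta$ is completely positive and $\tau$-symmetric, they exist in a tracial von Neumann algebra [Sh]. Since $\eta(1)=1$, they form a standard free semicircular family over $\mathbb C$ [NSS, Theorem 3.1].

For $U\subset\Omega_k$, let $\Pi_U(x)=\sum_{ab\in U}p_axp_b$. This is an orthogonal projection on $L^2$, and (2.1) gives
$$\|\Pi_UX_l\|_2^2=\nu(U).\tag{2.3}$$
The set $U_k=\{f_k=-1\}$ has Haar measure $1/2$, while $\nu(U_k)=\gamma_k/2$.

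## 3. Realizing small perturbations of semicircular cumulants

Let $I$ be a finite alphabet with an involution $i\mapsto\bar i$. For a word $w=i_1\cdots i_m$, put $w^*=\bar i_m\cdots\bar i_1$. Let $\kappa^0(i\,\bar i)=1$, and let $\kappa^0$ vanish on all other words. These are the cumulants of a free family of standard semicircular and circular variables.

**Proposition 3.1.** Let $\rho$ be a cyclically invariant function on nonempty words, with $\rho(w^*)=\overline{\rho(w)}$. Suppose that
$$\sum_{|w|=m}|\rho(iw)|\le100^{-m-1}\qquad(i\in I,\ m\ge0).$$
Then $L(\mathbb F_{|I|})$ contains elements $z_i$, with $z_i^*=z_{\bar i}$, whose free cumulants are $\kappa^0+\rho$.

No positivity is assumed, and the constant 100 does not depend on $|I|$.

*Proof.* Identify words with monomials in indeterminates $x_i$, where $x_i^*=x_{\bar i}$. Let $\mathcal A_r$ be the Banach algebra of series with norm $\|\sum c_ww\|_r=\sum|c_w|r^{|w|}$.

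For $0\le s\le1$, let $\mu_s$ be the unital functional with cumulants $\kappa^0+s\rho$. It is tracial and Hermitian. Since $|NC(m)|\le4^m$, we have $|\mu_s(w)|\le6^{|w|}$.

*Step 1: conjugate variables.* Fix $s$ and write $\mu=\mu_s$. For a monomial $P$, define
$$R_jP=\sum_{P=ux_jv}\mu(u)\,v,\qquad R'_jP=\sum_{P=ux_jv}u\,\mu(v).$$
Both maps are contractions on $\mathcal A_7$, because $\sum_{m\ge0}6^m7^{-m-1}=1$. By dominated convergence, they are norm-continuous in $s$.

For $w=j_1\cdots j_m$, put $R'_w=R'_{j_1}\cdots R'_{j_m}$. Then $\mu(R'_wP)$ is the sum of $\mu(P_0)\cdots\mu(P_m)$ over all factorizations $P=P_0x_{j_1}P_1\cdots x_{j_m}P_m$. Expanding the moment–cumulant formula by the block of the first letter gives
$$\mu(x_iP)=\mu(R'_{\bar i}P)+s\sum_w\rho(iw)\,\mu(R'_wP).\tag{3.1}$$

Given $\xi=(\xi_j)\in\mathcal A_7^I$, put $M_jH=\xi_jH-R_jH$ and $\Xi_w=M_{j_m}\cdots M_{j_1}1$. Consider the equations
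$$\xi_{\bar i}=x_i-s\sum_w\rho(iw)\,\Xi_w.\tag{3.2}$$
On the ball $\max_i\|\xi_{\bar i}-x_i\|_7\le1$, we have $\|M_j\|\le9$. Hence $\|\Xi_w\|_7\le9^m$, and $\Xi_w$ is $m9^{m-1}$-Lipschitz in $\xi$. Now
$$\sum_m9^m100^{-m-1}=\frac1{91},\qquad\sum_mm9^{m-1}100^{-m-1}=\frac1{91^2}.$$
By the contraction principle, (3.2) has a unique solution in this ball, and it is continuous in $s$.

Let $e_j(P)=\mu(\xi_jP)-\mu(R'_jP)$, and let $e$ be the largest norm of these functionals on $\mathcal A_7$. The Leibniz identity
$$\mu(R'_j(HP))=\mu((R_jH)P)+\mu(HR'_jP)$$
gives $\mu((M_jH)P)=\mu(HR'_jP)+e_j(HP)$. Iterating,
$$|\mu(\Xi_wP)-\mu(R'_wP)|\le m9^{m-1}e\,\|P\|_7.$$
Multiply (3.2) by $P$, apply $\mu$, and use (3.1). This gives $e\le e/91^2$, so $e=0$. Therefore
$$\mu(\Xi_wP)=\mu(R'_wP)\quad\text{for all }w,P.\tag{3.3}$$

*Step 2: a velocity field.* Put
$$v_{s,i}=\sum_w\frac{\rho(iw)}{|w|+1}\,\Xi_w,\qquad\text{so that }\|v_{s,i}\|_7\le\frac1{91}.$$
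Let $L_s$ be the derivation with $L_sx_i=v_{s,i}$.

Differentiate the moment–cumulant formula for a monomial $P$ with respect to $s$. One block receives the weight $\rho$, and each of its cyclic gaps contributes a moment. Marking one letter of that block, and then using (3.3) and traciality, gives
$$\frac d{ds}\mu_s(P)=\sum_i\sum_{P=ux_iu'}\sum_w\frac{\rho(iw)}{|w|+1}\,\mu_s\big(R'_w(u'u)\big)=\mu_s(L_sP).\tag{3.4}$$
As $\mu_s$ is Hermitian, (3.4) remains true if $v_{s,i}$ is replaced by $v_{s,\bar i}^*$. After averaging, we may assume that $v_{s,i}^*=v_{s,\bar i}$.

*Step 3: the flow.* Take $z(0)$ in $L(\mathbb F_{|I|})$ with cumulants $\kappa^0$; its entries have norm 2. Solve $\dot z_i(s)=v_{s,i}(z(s))$. On the operator-norm ball of radius 6, the vector field is Lipschitz and bounded by $1/91$. So the solution exists on $[0,1]$, with $\|z_i(s)\|<3$ and $z_i(s)^*=z_{\bar i}(s)$.

The law of $z(s)$ also satisfies (3.4). Its difference $\Delta_s$ from $\mu_s$ has norm at most 2 on $\mathcal A_6$. For $6\le r<r'\le7$, the inequality $mr^{m-1}(r'-r)\le r'^m$ gives
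$$\|L_sP\|_r\le\frac{\|P\|_{r'}}{91(r'-r)}.$$
Thus $\Delta_s(P)=\int_0^s\Delta_u(L_uP)\,du$ holds on $\mathcal A_r$ for every $r>6$. Iterate this $N$ times, decreasing the radius by $1/N$ each time:
$$|\Delta_s(P)|\le\frac2{N!}\Big(\frac N{91}\Big)^N\|P\|_7\longrightarrow0.$$
Hence $z(1)$ has law $\mu_1$. ∎

## 4. Noise on Y hides the singularity

### Formal semicircular variables

Let $\mathcal W\subset A$ be the Wiener algebra, with submultiplicative norm $\|f\|_{\mathcal W}=\sum_F|\hat f(F)|$. It contains $Y$, and $\|p_a\|_{\mathcal W}=1$. A *multiplier* is a map $\theta(r_F)=\hat\theta(F)r_F$ with $\hat\theta$ real and bounded. Its norm on $\mathcal W$ is $\sup|\hat\theta|$. The maps $\tau$, $\eta$ and $E_{D_k}$ are multipliers.

Given multipliers $\theta_j$, let $\mathcal B=\mathcal W\langle V_j\rangle$, where the $V_j$ are self-adjoint indeterminates. Define $E:\mathcal B\to\mathcal W$ by declaring the only nonzero cumulants of the $V_j$ to be $\kappa^{\mathcal W}(V_jf,V_j)=\theta_j(f)$. Thus $E$ is a sum over noncrossing pairings.

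The functional $\tau=\tau\circ E$ need not be positive, but it is a Hermitian trace. To see this, take a monomial whose coefficients are characters. Each pair contributes $\hat\theta_j(F)$, where $r_F$ is the product of the coefficients it encloses. The trace vanishes unless the product of all coefficients is 1. In that case the products inside and outside each pair agree, so the sum is invariant under rotation and reversal.

**Lemma 4.1.** Let $D=\mathbb C$ or $D=D_k$. Suppose a subfamily of the $V_j$ satisfies $\theta_j=E_D\theta_jE_D$. Then it is free over $D$ from the algebra $\mathcal B'$ generated by $\mathcal W$ and the remaining variables. Its $D$-valued cumulants are the restrictions of its $\mathcal W$-valued ones.

*Proof.* Define $E':\mathcal B\to\mathcal B'$ by making the subfamily semicircular over $\mathcal B'$, with covariances $\theta_j\circ E$. Fixing a pairing of the subfamily and summing over pairings of the remaining letters shows that $EE'=E$.

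These $\mathcal B'$-valued cumulants are unchanged when $E_DE$ is applied to their coefficients and to their values. By [NSS, Theorem 3.5], this factorization implies freeness from $\mathcal B'$ over $D$. That implication is purely algebraic; the faithfulness hypothesis in [NSS] is used only for the converse. The last assertion is [NSS, Theorem 3.1]. ∎

### The main step

Write $X_t=X+\sqrt t\,S$ and $Y_t=Y+\sqrt t\,T$, where $(S,T)$ is a standard semicircular family free from $(X,Y)$.

**Proposition 4.2.** There is $k_0=k_0(n)$ with the following property. Let $k\ge k_0$, $t\ge3200^2/d_k$ and $\varepsilon^2=g_k/2$. Then $(X,Y_t)$ has the same law as $(X'+\varepsilon S',Y')$, where $(X',Y')$ is an embeddable self-adjoint tuple and $S'$ is a standard semicircular family free from it.

*Proof.* Write $d=d_k$ and $D=D_k$. Build $\mathcal B$ from the following variables, where $1\le l\le n$.

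| Variable | Covariance |
|---|---|
| $S'_l$ and $T$ | $\tau$ |
| $G_l$ | $\eta E_D-\varepsilon^2\tau$ |
| $Q_l$ | $\eta-\eta E_D$ |

Covariances add, so $(G+Q+\varepsilon S',\,Y+\sqrt t\,T)$ has the law of $(X,Y_t)$. By Lemma 4.1, $S'$ is free over $\mathbb C$ from everything else. It therefore suffices to realize the law of $(G+Q,\,Y+\sqrt t\,T)$ in an embeddable algebra.

*Passing to matrix entries.* Put $Y^\circ=Y-E_DY$ and $h_{ab}=(\sigma_k(ab)-\varepsilon^2)^{1/2}$. Then $\|Y^\circ\|_{\mathcal W}=1/d$ and $h_{ab}\ge\varepsilon$. Use the alphabet $I=\{0,\dots,n\}\times\Omega_k^2$, with $\overline{(l,a,b)}=(l,b,a)$. Define
$$z_{0ab}=\sqrt d\;p_a\big(T+Y^\circ/\sqrt t\big)p_b,\qquad z_{lab}=\frac{\sqrt d}{h_{ab}}\,p_a(G_l+Q_l)p_b\quad(l\ge1).$$
Then
$$G_l+Q_l=d^{-1/2}\sum_{a,b}h_{ab}z_{lab},\qquad Y+\sqrt t\,T=E_DY+\sqrt{t/d}\,\sum_{a,b}z_{0ab}.\tag{4.1}$$

Let $w=i_1\cdots i_m$, with $i_j=(l_j,a_j,b_j)$. Call $w$ *closed* if $b_j=a_{j+1}$ for all $j$, cyclically. Define a scalar $\kappa(w)$ by
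$$\kappa^D(z_{i_1},\dots,z_{i_m})=\kappa(w)\,p_{a_1}.$$
It vanishes unless $w$ is closed. For closed $w$, the $D$-valued moment–cumulant formula becomes
$$d\,\tau(z_{i_1}\cdots z_{i_m})=\sum_{\pi\in NC(m)}\prod_{B\in\pi}\kappa(w|_B).\tag{4.2}$$
Indeed, an interval block contributes zero unless it is closed, and removing a closed interval leaves a closed word. By (4.2) and induction on length, $\kappa$ is cyclically invariant and $\kappa(w^*)=\overline{\kappa(w)}$.

*Estimating the cumulants.* By Lemma 4.1, $(G,T)$ is free over $D$ from $(Q,Y^\circ)$, so their contributions to $\kappa$ add. By (2.1) and our normalization, $(G,T)$ contributes exactly $\kappa^0$. Let $\rho$ be the contribution of $(Q,Y^\circ)$.

By (2.2), the covariance of $Q_l$ has norm at most $\lambda=2d^{-9/2}$ on $\mathcal W$. Consider a monomial with $e$ letters from $Q$ and coefficients in $\mathcal W$. Its expectation has $\mathcal W$-norm at most $(2\sqrt\lambda)^e$ times the product of the norms of the coefficients. The same bound holds for nested $D$-valued expectations, since $E_D$ is contractive.

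Möbius inversion on $NC(m)$ has at most $4^m$ terms, with coefficients of modulus at most $4^m$. Hence, if $w$ has $e$ letters with $l\ge1$ and $f$ letters with $l=0$,
$$|\rho(w)|\le\alpha^e\beta^f,\qquad\alpha=\frac{32\sqrt{d\lambda}}{\varepsilon},\qquad\beta=\frac{16}{\sqrt{dt}}.$$

Since $Y^\circ$ commutes with $D$, only diagonal letters $(0,a,a)$ contribute among those with $l=0$. So in a word with $\rho(w)\ne0$, each letter has one possible successor of weight $\beta$ and $nd$ of weight $\alpha$. Therefore
$$\sum_{|w|=m}|\rho(iw)|\le(\beta+nd\alpha)^{m+1}.$$
The hypothesis on $t$ gives $\beta\le1/200$. By (2.1), $nd\alpha\le64n\,d^{-3/4+1/90}$, which is at most $1/200$ for $k\ge k_0(n)$.

*Realization.* Proposition 3.1 gives elements $\tilde z_i\in L(\mathbb F_{|I|})$ with scalar cumulants $\kappa$. By (4.2), the family $(e_{aa}\otimes1,\ e_{ab}\otimes\tilde z_{lab})$ in $M_d\otimes L(\mathbb F_{|I|})$ has the same law as $(p_a,z_{lab})$. Words that are not closed have trace zero on both sides. This algebra is embeddable, and (4.1) defines the required tuple $(X',Y')$ in it. ∎

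**Corollary 4.3.** For $0<t\le1$, the tuple $(X_t,Y_t)$ has the law of some $(X'+\varepsilon_tS',Y')$ as above, with $\varepsilon_t^2\ge c\,t^{1/4}$. If $\ell<\infty$, then also $\varepsilon_t^2\ge g_\ell/2$. The tuple $(X,Y)$ is embeddable.

*Proof.* Take the least $k\ge k_0$ with $td_k\ge3200^2$, and put $\varepsilon_t^2=g_k/2+t$. Minimality gives $d_k\le Ct^{-10}$. By (2.1), $g_k\ge c\,t^{2/9}\ge c\,t^{1/4}$. If $\ell<\infty$, then $g_k\ge g_\ell$ for all $k$.

Embeddability is preserved by free products and by bounded limits in law. Letting $t\to0$ proves the last assertion. ∎

## 5. Lower bounds on entropy

**Proposition 5.1.** For $0<t\le1$, we have $\chi(X_t,Y_t)\ge\chi(Y)+\frac n2\log(2\pi\varepsilon_t^2)$.

*Proof.* Use the representation in Corollary 4.3. Fix uniformly bounded $N\times N$ matrix models $(\mathbf x_N,\mathbf y_N)$ for $(X',Y')$. Fix also a moment neighbourhood of $(X_t,Y_t)$.

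For large $N$, every sufficiently accurate bounded microstate $\mathbf y$ of the single variable $Y'$ is close in $\|\cdot\|_2$ to a unitary conjugate $u\mathbf y_Nu^*$. Then $(u\mathbf x_Nu^*,\mathbf y)$ is a microstate of $(X',Y')$, as accurate as we wish.

Let $\mathbf h$ be a standard GUE $n$-tuple. Asymptotic freeness [V1] holds uniformly over bounded deterministic tuples, by compactness of the space of laws. So with probability at least $1/2$, the tuple $(u\mathbf x_Nu^*+\varepsilon_t\mathbf h,\ \mathbf y)$ lies in our neighbourhood and satisfies a fixed norm cutoff.

The density of $\varepsilon_t\mathbf h$ is at most $(N/2\pi\varepsilon_t^2)^{nN^2/2}$. Hence the fibre of the microstate space over $\mathbf y$ has volume at least $\frac12(2\pi\varepsilon_t^2/N)^{nN^2/2}$. Integrating over $\mathbf y$ gives
$$\chi(X_t,Y_t)\ge\chi(Y_t)+\tfrac n2\log(2\pi\varepsilon_t^2).$$
Finally, $\chi(Y_t)\ge\chi(Y)$ by (F1). ∎

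**Proposition 5.2.** For $0<t\le1$, we have $\Phi^*(X_t,Y_t)\le Ct^{-3/4}$. Consequently $\chi^*(X,Y)\ge-C$.

*Proof.* Let $\xi_1,\dots,\xi_n,\zeta$ be the conjugate variables of $(X_t,Y_t)$. Their norms depend only on the law. By Corollary 4.3 and (F2),
$$\|\xi_l\|_2\le\varepsilon_t^{-1}\le Ct^{-1/8},\qquad\|\zeta\|_2\le t^{-1/2},\qquad\tau(\zeta T)=\sqrt t\,\|\zeta\|_2^2.$$
The identity (F3) reads
$$[\zeta,Y]=-\sum_l[\xi_l,X_{t,l}]-\sqrt t\,[\zeta,T].$$
Since $\|X_{t,l}\|\le3$ and $\|T\|=2$, we obtain $\|[\zeta,Y]\|_2\le\Lambda:=Ct^{-1/8}$.

As $T$ is free from $Y$, the map $f\otimes g\mapsto f(Y)Tg(Y)$ extends to an isometry on $L^2([-1,1]^2,dx\,dy/4)$. It carries multiplication by $x-y$ to $[Y,\cdot\,]$. For $h>0$, apply it to
$$1=1_{|x-y|\le h}+(x-y)\,\frac{1_{|x-y|>h}}{x-y}.$$
This gives $T=T'+[Y,T'']$, with $\|T'\|_2^2\le h$ and $\|T''\|_2^2\le1/h$. Therefore
$$\sqrt t\,\|\zeta\|_2^2=\tau(\zeta T')+\tau([\zeta,Y]T'')\le\sqrt h\,\|\zeta\|_2+\Lambda/\sqrt h.$$
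Taking $h=\Lambda/\|\zeta\|_2$ yields $\|\zeta\|_2^2\le(4\Lambda/t)^{2/3}\le Ct^{-3/4}$.

The resulting bound on $\Phi^*$ is integrable at 0. For $t\ge1$, (F2) gives $\Phi^*(X_t,Y_t)\le(n+1)/t$. Together these give $\chi^*(X,Y)\ge-C$. ∎

## 6. Upper bounds on entropy

**Lemma 6.1.** Let $Z$ be a self-adjoint $n$-tuple, and let $W$ be a single variable with finite entropy. Then
$$\chi(Z,W)\le\limsup_{K\to\infty}\big(\chi^*(Z,KW)-\log K\big)\le\chi^*(Z:W^*(W))+\chi(W).$$

*Proof.* The first inequality follows from (F1). For the second, (F2) gives
$$\Phi^*(Z_s,\,KW+\sqrt s\,T)\ge\Phi^*\big(Z_s:W^*(W+\sqrt s\,T/K)\big)+\Phi^*(KW+\sqrt s\,T).$$
In the integral defining $\chi^*$, the last term contributes $\chi^*(KW)=\chi(W)+\log K$.

The first term on the right has lower limit at least $\Phi^*(Z_s:W^*(W))$ as $K\to\infty$. Indeed,
$$\|\xi_l\|_2^2=\sup_P\big(2\operatorname{Re}(\tau\otimes\tau)(\partial_lP)-\|P\|_2^2\big),$$
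with $P$ ranging over polynomials, is lower semicontinuous in the law. This term is also at least $\sum_l(\|Z_l\|_2^2+s)^{-1}$, by Cauchy–Schwarz. So Fatou's lemma applies and gives the claim. ∎

**Lemma 6.2.** Let $(q_a)_{a\in\Omega_k}$ be a partition of unity in $B$ into projections of equal trace. Put $\Pi(x)=\sum_{ab\in U_k}q_axq_b$. If $\|Z_l\|_2^2\le2$ and $\|\Pi Z_l\|_2^2\le u$ for $1\le l\le n$, then
$$\chi^*(Z:B)\le\tfrac n4\log u+C.$$

*Proof.* The vectors $\Pi Z_{s,l}$ and $(1-\Pi)Z_{s,l}$ are orthogonal. Their squared norms are at most $u+s/2$ and $2+s/2$. Since $U_k$ has Haar measure $1/2$, each has inner product $1/2$ with the $l$th conjugate variable of $Z_s$ relative to $B$. Bessel's inequality gives
$$\Phi^*(Z_s:B)\ge\frac n2\Big(\frac1{2u+s}+\frac1{4+s}\Big).$$
Now integrate. ∎

Taking $q_a=p_a$ and using (2.3), we obtain
$$\chi^*(X:A)\le\tfrac n4\log\gamma_k+C\quad\text{for every }k.\tag{6.1}$$

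For the rest of this section, $\ell=\infty$.

**Proposition 6.3.** For small $t$, we have $\chi(X_t,Y_t)\le\frac n{36000}\log t+C$.

*Proof.* We first compare spectral projections of $Y$ and $Y_t$. The law of $Y_t$ has no atoms, since its entropy is finite. Let $P=1_{Y>y}$, and let $P'$ be the upper spectral projection of $Y_t$ with the same trace. Put $v=\|P-P'\|_2^2$.

Among projections of its trace, $P'$ maximizes $\tau(Y_t\,\cdot)$. Hence
$$\tau\big(|Y-y|(P-P')^2\big)=\tau\big((Y-y)(P-P')\big)\le\tau\big((Y-Y_t)(P-P')\big)\le\sqrt{tv}.$$
Since $(P-P')^2\le1$ and $\tau(1_{|Y-y|\le s})\le s$, the left side is at least $\int_0^v(v-s)\,ds=v^2/2$. So $\|P-P'\|_2\le(4t)^{1/6}$.

Choose $k$ with $d_k^{-180}<t\le d_k^{-18}$. Each $p_a$, $a\in\Omega_k$, is a difference of two upper spectral projections of $Y$. The corresponding projections $q_a\in W^*(Y_t)$ satisfy $\|q_a-p_a\|_2\le Ct^{1/6}$. With $\Pi$ as in Lemma 6.2, (2.3) gives
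$$\|\Pi X_{t,l}\|_2\le\sqrt{\gamma_k}+\sqrt t+Cd_k^2\,t^{1/6}\le C\sqrt{\gamma_k}.$$
Lemmas 6.1 and 6.2 now give $\chi(X_t,Y_t)\le\frac n4\log\gamma_k+C$. Finally, $\gamma_k=d_k^{-1/50}<t^{1/9000}$. ∎

**Proposition 6.4.** The algebra $W^*(X,Y)$ is strongly 1-bounded.

*Proof.* The set $\{f_{j+1}=\dots=f_{2j}=1\}$ has Haar measure $2^{-j}$. Its $\nu$-measure tends to 1, because $\sum\gamma_k<\infty$. So, given $0<\varepsilon<1/2$, we can choose $k$ and $U\subset\Omega_k$ of Haar measure $\alpha$ such that
$$1/d_k<\varepsilon,\qquad\alpha\le1/|\log\varepsilon|,\qquad\nu(U^c)<\varepsilon^2.$$
Then $\|Y-E_{D_k}Y\|_2<\varepsilon$ and, by (2.3), $\|X_l-\Pi_UX_l\|_2<\varepsilon$.

Fix a partition of unity $(P_a)$ in $M_N$ with ranks $N/d_k+O(1)$. Obtain $\mathbf y_N$ from $E_{D_k}Y$ by replacing each $p_a$ with $P_a$. Let $H_N$ be the real space of self-adjoint matrices supported on the blocks with $ab\in U$. Its dimension is $(\alpha+o(1))N^2$.

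Given a microstate $(\mathbf x,\mathbf y)$ with cutoff 3, choose a unitary $u$ so that the $uP_au^*$ correspond to consecutive groups of eigenvalues of $\mathbf y$, ordered like the $p_a$. Since $Y$ has no atoms, the law of $(\mathbf x,\mathbf y,(uP_au^*)_a)$ tends to that of $(X,Y,(p_a)_a)$ as the accuracy and $N$ increase.

Thus, for accurate microstates, $u^*\mathbf yu$ is within $\varepsilon$ of $\mathbf y_N$. Likewise each $u^*\mathbf x_lu$ is within $\varepsilon$ of the $\|\cdot\|_2$-ball of radius 3 in $H_N$. This ball has an $\varepsilon$-net of size at most $(C/\varepsilon)^{\dim H_N}$. The unitary group has an operator-norm $\varepsilon$-net of size at most $(C/\varepsilon)^{N^2}$ [Sz]. Therefore
$$\mathbb K_{C\varepsilon}(X,Y)\le(1+n\alpha)\log(C/\varepsilon)\le|\log\varepsilon|+C.$$
Since $\chi(Y)>-\infty$, (F4) applies. ∎

## 7. Proofs of the theorems

**Proof of Theorem A.** Take $\ell=\infty$. The algebra is embeddable by Corollary 4.3. Proposition 6.4 and (F4) give strong 1-boundedness and $\delta_0=1$.

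Corollary 4.3 and Propositions 5.1 and 6.3 give, for small $t$,
$$\frac n8\log t-C\le\chi(X_t,Y_t)\le\frac n{36000}\log t+C.$$
Dividing by $|\log\sqrt t|$ yields the bounds on $\delta$.

Proposition 5.2 gives $\chi^*(X,Y)>-\infty$. By (F1), $\chi^*(X_t,Y_t)$ is then bounded for $t\le1$, so $\delta^*=n+1$. Finally, (6.1) and Lemma 6.1 give $\chi(X,Y)=-\infty$. ∎

**Proof of Theorem B.** Letting $k\to\infty$ in (6.1) proves (2). Then (1) follows from Lemma 6.1.

For (3), recall from [V6] that $i^*=\frac12\int_0^\infty\|j_t\|_2^2\,dt$. Here $j_t$ is the liberation gradient of $u_tW^*(X)u_t^*$ and $A$, and $u_t$ is a free unitary Brownian motion, free from $(X,Y)$. The integrand is infinite if $j_t$ does not exist. Otherwise $\tau(j_tx)=(\tau\otimes\tau)(\mathfrak d x)$, where the derivation $\mathfrak d$ vanishes on $A$ and sends $Z\in u_tW^*(X)u_t^*$ to $Z\otimes1-1\otimes Z$.

Put $Z=u_tX_1u_t^*$, so that $\|Z-X_1\|_2\le C\sqrt t$. Choose $k$ with $\gamma_k\le t$, and put $V=\Pi_{U_k}Z$. By (2.3), both $\|V\|_2$ and $\|[Z,V]\|_2$ are at most $C\sqrt t$. Using $\tau(Z)=0$ and $\tau(Z^2)=1$, the Leibniz rule gives
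$$(\tau\otimes\tau)(\mathfrak d[Z,V])=1-2\|V\|_2^2-2\sum_{ab\in U_k}\tau(p_aZ)\,\tau(p_bZ).$$
Since $E_A(X_1)=0$, we have $\sum_a|\tau(p_aZ)|\le\|Z-X_1\|_2$. So the right side is $1-O(t)$. By Cauchy–Schwarz, $\|j_t\|_2^2\ge c/t$ for small $t$. Hence $i^*=\infty$. ∎

**Proof of Theorem C.** Take $n=m-1$ and $\ell<\infty$. Corollary 4.3, Proposition 5.1 and upper semicontinuity give
$$\chi(X,Y)\ge\chi(Y)+\tfrac n2\log(\pi g_\ell)>-\infty.$$
Lemma 6.1 and (6.1) give $\chi(X,Y)\le\frac n4\log\gamma_\ell+C$, which tends to $-\infty$ as $\ell\to\infty$. By Proposition 5.2, $\chi^*(X,Y)\ge-C$ independently of $\ell$. Take $\ell$ large. ∎

**Remark.** The tuple of Theorem A has infinite free Fisher information. We do not decide whether finite free Fisher information forces $\delta_0$ to be maximal for embeddable tuples.

## References

- [BCG] P. Biane, M. Capitaine, A. Guionnet, *Large deviation bounds for matrix Brownian motion*, Invent. Math. 152 (2003).
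- [BV] H. Bercovici, D. Voiculescu, *Superconvergence to the central limit and failure of the Cramér theorem for free random variables*, Probab. Theory Related Fields 103 (1995).
- [CS] A. Connes, D. Shlyakhtenko, *L²-homology for von Neumann algebras*, J. Reine Angew. Math. 586 (2005).
- [D] Y. Dabrowski, *A free stochastic partial differential equation*, Ann. Inst. H. Poincaré Probab. Statist. 50 (2014).
- [DGS] Y. Dabrowski, A. Guionnet, D. Shlyakhtenko, *Free transport for convex potentials*, arXiv:1701.00132.
- [GS] A. Guionnet, D. Shlyakhtenko, *Free monotone transport*, Invent. Math. 197 (2014).
- [H] B. Hayes, *1-bounded entropy and regularity problems in von Neumann algebras*, Int. Math. Res. Not. (2018).
- [Je] D. Jekel, *On counterexamples to the unification of free entropy*, arXiv:2610.27243.
- [Ju] K. Jung, *Strongly 1-bounded von Neumann algebras*, Geom. Funct. Anal. 17 (2007); arXiv:math/0510576.
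- [MIP] Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, *MIP\*=RE*, arXiv:2001.04383.
- [NSS] A. Nica, D. Shlyakhtenko, R. Speicher, *Operator-valued distributions. I. Characterizations of freeness*, Int. Math. Res. Not. (2002).
- [O1] OpenAI, *A finite-entropy separation of microstates and nonmicrostates free entropy*, preprint (2026), github.com/openai/math.
- [O2] OpenAI, *An isomorphism of the free group factors*, preprint (2026), github.com/openai/math.
- [Sh] D. Shlyakhtenko, *A-valued semicircular systems*, J. Funct. Anal. 166 (1999).
- [Sz] S. Szarek, *Nets of Grassmann manifold and orthogonal group*, Proc. Research Workshop on Banach Space Theory, Univ. Iowa (1982).
- [U] Y. Ueda, *Orbital free entropy, revisited*, arXiv:1210.6421.
- [V1] D. Voiculescu, *A strengthened asymptotic freeness result for random matrices with applications to free entropy*, Int. Math. Res. Not. (1998).
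- [V2, V3, V5, V6] D. Voiculescu, *The analogues of entropy and of Fisher's information measure in free probability theory*. II, Invent. Math. 118 (1994); III, Geom. Funct. Anal. 6 (1996); V, Invent. Math. 132 (1998); VI, Adv. Math. 146 (1999).
- [Vs] D. Voiculescu, *Free entropy*, Bull. London Math. Soc. 34 (2002); arXiv:math/0103168.
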